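# Linearity of flat affine group schemes over Artinian rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** B. Conrad asked whether every smooth affine group scheme over the dual numbers is a closed subgroup of some $\mathrm{GL}_n$. We answer this question, and its version for flat groups of finite type, over every Artinian ring. Over an Artinian local ring that is not a field, the answer is yes exactly when the residue characteristic is positive. The positive answer follows from a general theorem: for algebraic stacks with affine stabilizers, the resolution property lifts along every nilpotent thickening whose ideal is killed by a positive integer.

## 1. Introduction

Let $G$ be a flat affine group scheme of finite type over a Noetherian ring $R$. Call $G$ *linear* if it is a closed subgroup of some $\mathrm{GL}_{n,R}$. Call it *strongly linear* if the embedding can be chosen so that $\mathrm{GL}_{n,R}/G$ is a quasi-affine scheme.

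### Previous results

Linearity is classical over a field. It holds over Dedekind rings [BT, 1.4.5] and over regular rings of dimension at most two [SGA3, VI$_B$, §13]; see also [Se, Th]. Over other bases the known results concern special groups:

- Finite flat groups are linear, by the regular representation.
- A reductive group is linear exactly when its radical is isotrivial (Thomason [Th], Gille [Gi]).
- Linearly reductive groups are linear Nisnevich locally (Alper–Hall–Rydh [AHR]).

Conrad [Co] asked whether all smooth affine groups over $k[\varepsilon]/(\varepsilon^2)$ are linear; the question is recalled in [BHM, §1]. Earlier, Simpson had conjectured that flat affine groups of finite type are linear étale locally on the base [Si, Conjecture 10.4.2]. A positive answer over all Artinian rings was announced in the preprint [BR], which was withdrawn.

### New results

**Theorem A.** *Let $R$ be a Noetherian ring such that $R_{\rm red}$ is regular of dimension at most two, for example an Artinian ring. The following are equivalent.*

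1. *The ring $R\otimes\mathbb Q$ is reduced (possibly zero).*
2. *Every flat affine $R$-group scheme of finite type is strongly linear.*
3. *Every smooth affine $R$-group scheme with connected fibres is linear.*

Thus Conrad's question has a positive answer if $\operatorname{char}k>0$ and a negative answer if $\operatorname{char}k=0$. The positive answer also holds in mixed characteristic, for instance over $\mathbb Z/p^n$, with no condition on the special fibre. The negative answer comes from an elementary example, for which I claim no priority. The substance of the theorem is (1)⇒(2).

An algebraic stack is *basic* if it has the form $[U/\mathrm{GL}_n]$ with $U$ a quasi-affine scheme. A Noetherian stack has the *resolution property* if every coherent sheaf is a quotient of a vector bundle. We use the following theorem.

**Totaro–Gross theorem** [To, Gr]. *A Noetherian algebraic stack with affine stabilizers has the resolution property if and only if it is basic.*

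**Theorem B.** *Let $X_0\subset X$ be a closed immersion of algebraic stacks whose ideal is nilpotent and killed by a positive integer. If $X_0$ is basic, then so is $X$.*

Two cases are standard. For algebraic spaces over $\mathbb F_p$, a power of Frobenius gives an affine morphism $X\to X_0$. If $X_0$ has no higher quasi-coherent cohomology, then all its vector bundles lift. Neither argument applies to a general classifying stack, whose Frobenius is not representable and whose cohomology does not vanish. In mixed characteristic there is no Frobenius on $X$ at all.

The geometric input to Theorem B is the following. We write $\operatorname{Fr}(V)$ for the frame bundle of a vector bundle $V$.

**Theorem C.** *Let $V$ be a vector bundle on an algebraic stack $X$ such that $\operatorname{Fr}(V)$ is a quasi-affine scheme. There is a vector bundle $Q$ on $X$ such that the quasi-affine scheme $P=\operatorname{Fr}(V)\times_X\operatorname{Fr}(Q)$ satisfies*
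$$H^i(P,\mathcal F)=0\qquad(i\ge2)$$
*for every quasi-coherent sheaf $\mathcal F$ killed by a positive integer.*

Section 7 gives two further consequences, including linearity over cuspidal curves in characteristic $p$.

### Method

The strategy resembles that of the fibre criterion for flatness of Duong, Hai and Hung [DHH, Lemma 3.1], later extended in [HNS]. They handle torsion by dévissage to modules killed by one prime. They then apply a vanishing statement on the fibre that holds for all modules, with no finiteness hypothesis.

Our argument has a similar shape, with an obstruction group $H^2$ in place of $\operatorname{Tor}_1$. Theorem C is the vanishing statement. Because it needs no finiteness, it kills the obstruction to lifting $P$ once the coefficients are enlarged to the infinite-dimensional regular representation. A Steinberg module then brings us back to finite rank.

The borrowed ideas are Totaro's affine morphism to a punctured affine space [To], the Frobenius vanishing argument of Peskine and Szpiro [PS], and the use of large Steinberg modules as in [Ha, CPSK].

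## 2. Preliminaries

Vector bundles have constant finite rank, and quasi-affine schemes are quasi-compact. Call a vector bundle $V$ of rank $n$ on $X$ a *tensor generator* if $\operatorname{Fr}(V)$ is a quasi-affine scheme. Equivalently, $X\to B\mathrm{GL}_n$ is quasi-affine. Thus $X$ is basic exactly when it has a tensor generator. A basic stack is quasi-compact with affine diagonal.

Suppose $X$ is quasi-compact with affine diagonal, and let $T\to X$ be a smooth surjection from an affine scheme. The $(j+1)$-fold fibre products $T^j=T\times_X\dots\times_XT$ are affine. For quasi-coherent $\mathcal F$, the Čech complex $\Gamma(T^\bullet,\mathcal F)$ computes $H^*(X,\mathcal F)$. In particular, cohomology commutes with filtered colimits and is unchanged by affine pushforward.

If $Z_0\subset Z$ is a square-zero thickening of algebraic stacks and $Z_0$ is a scheme, or an affine scheme, then so is $Z$ [St, More on Morphisms of Stacks, "Thickenings"]. Consequently, a square-zero thickening of a quasi-compact stack with affine diagonal again has these properties.

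**Lemma 2.1.** *Let $A,B,V,S$ be vector bundles on $X$.*

*(a) If $\operatorname{Fr}(A)\times_X\operatorname{Fr}(B)$ is a quasi-affine scheme, then $A\oplus B$ is a tensor generator. This applies in particular if $A$ is a tensor generator.*

*(b) If $V$ is a tensor generator and $S$ has positive rank, then $S\oplus(V\otimes S)$ is a tensor generator.*

*Proof.* (a) Let $a,b$ be the ranks. By hypothesis, $X\to B\mathrm{GL}_a\times B\mathrm{GL}_b$ is quasi-affine. The direct sum morphism $B\mathrm{GL}_a\times B\mathrm{GL}_b\to B\mathrm{GL}_{a+b}$ is affine, since its pullback to $\operatorname{Spec}\mathbb Z$ is the affine scheme of idempotent matrices of rank $a$. So the composite is quasi-affine.

(b) Let $n,d$ be the ranks of $V,S$. The morphism $B\mathrm{GL}_n\to B\mathrm{GL}_{nd}$ given by $-\otimes\mathcal O^d$ is affine. Indeed, by Morita equivalence its pullback to $\operatorname{Spec}\mathbb Z$ is the affine scheme of unital algebra homomorphisms $M_d\to M_{nd}$.

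The stack $Z=\operatorname{Fr}(S)$ is affine over $X$, so $V|_Z$ is a tensor generator. Hence so is $(V\otimes S)|_Z\cong V|_Z\otimes\mathcal O^d$. This says that $\operatorname{Fr}(S)\times_X\operatorname{Fr}(V\otimes S)$ is quasi-affine. Apply (a). ∎

**Lemma 2.2.** *Let $X_0\subset X$ be defined by an ideal $I$ with $I^2=0$ and $pI=0$, where $p$ is prime. A vector bundle $W$ on $X$ is a tensor generator if $W|_{X_0}$ is one.*

*Proof.* The stack $Z=\operatorname{Fr}(W)$ is a square-zero thickening of the quasi-affine scheme $Z_0=\operatorname{Fr}(W|_{X_0})$, so it is a scheme. Choose finitely many $f_i\in\Gamma(Z_0,\mathcal O)$ whose nonvanishing loci are affine and cover $Z_0$.

For local sections $u$ of $\mathcal O_Z$ and $v$ of $I\mathcal O_Z$ we have $(u+v)^p=u^p$. So the $p$-th powers of local lifts of $f_i$ glue to a function $F_i$ on $Z$. The nonvanishing locus of $F_i$ is a thickening of that of $f_i$, so it is affine. These finitely many loci cover $Z$, so $Z$ is quasi-affine. ∎

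The next lemma is known; compare [Se], [Th] and [SGA3, VI$_B$, §13]. The last step of its proof is that of [Ho, Proposition 1.4.4].

**Lemma 2.3.** *Let $R$ be regular Noetherian of dimension at most two, and let $G$ be a flat affine $R$-group scheme. Every finite subset of a $G$-module $M$ lies in the image of a $G$-linear map $L\to M$ with $L$ finite free over $R$.*

*Proof.* It suffices to treat one element and to find a finite projective $L$, since we can add a complement with trivial action. We may therefore assume that $R$ is a domain.

The regular representation $C=R[G]$ is the filtered union of its finitely generated $G$-submodules $N$ [Se, §1.5]. Since $C$ is flat, duals of finitely generated $G$-modules are $G$-modules, and
$$\operatorname{Hom}_R(N,C)=N^\vee\otimes C=\operatorname{Hom}_R(N^{\vee\vee},C).$$
So $N\subset C$ extends to a map $N^{\vee\vee}\to C$. This map is injective and $G$-linear, because both properties can be checked over the fraction field. Finitely generated reflexive $R$-modules are projective. Hence $C$ is a filtered union of $G$-submodules $C_\lambda$ that are finite projective over $R$.

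The counit $e:C\to R$ induces an isomorphism $(M\otimes C)^G\cong M$ [Ja, I.3.7]. Therefore
$$M\cong\varinjlim\,(M\otimes C_\lambda)^G=\varinjlim\operatorname{Hom}_G(C_\lambda^\vee,M),$$
where a map $f$ on the right corresponds to $f(e|_{C_\lambda})\in M$. ∎

**Lemma 2.4.** *A flat affine group scheme $G$ of finite type over a Noetherian ring $R$ is strongly linear if and only if $BG$ is basic.*

*Proof.* If $G$ is strongly linear, then $BG=[\mathrm{GL}_n\backslash(\mathrm{GL}_{n,R}/G)]$ is basic.

Conversely, a tensor generator on $BG$ is a representation on a finite projective $R$-module. By Lemma 2.1(a), we may add a complement with trivial action and assume the module is free. We obtain a homomorphism $G\to\mathrm{GL}_{n,R}$ such that $U=[\mathrm{GL}_{n,R}/G]$ is a quasi-affine scheme. This homomorphism is the base change, along $\mathrm{GL}_{n,R}\to U$, of the section $\operatorname{Spec}R\to U$ given by the identity matrix. That section is a closed immersion because $U$ is separated. ∎

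## 3. Proof of Theorem C

For $m\ge2$, let $\Sigma_m$ be the $\mathbb Z$-scheme of surjections $\mathcal O^m\to\mathcal O^{m-1}$. It is open in the affine space of $(m-1)\times m$ matrices. The following lemma is a case of the argument of [PS, III.4.1].

**Lemma 3.1.** *If a quasi-coherent sheaf $\mathcal F$ on $\Sigma_m$ is killed by a positive integer, then $H^i(\Sigma_m,\mathcal F)=0$ for $i\ge2$.*

*Proof.* By dévissage we may assume that $p\mathcal F=0$ for a prime $p$. Let $D=\mathbb F_p[x_{ij}]$ be the coordinate ring of the space of $(m-1)\times m$ matrices over $\mathbb F_p$, and let $\mathfrak a$ be the ideal of maximal minors. We have the Hilbert–Burch resolution
$$0\to D^{m-1}\to D^m\to D\to D/\mathfrak a\to0 .$$

For $q=p^r$, let $\mathfrak a^{[q]}$ be the ideal generated by the $q$-th powers of these minors. The Frobenius of $D$ is flat, so base change along its $r$-th power gives a free resolution of $D/\mathfrak a^{[q]}$ of length two. The ideals $\mathfrak a^{[q]}$ are cofinal with the powers of $\mathfrak a$. Hence, for every $D$-module $N$,
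$$H^j_{\mathfrak a}(N)=\varinjlim_q\operatorname{Ext}^j_D(D/\mathfrak a^{[q]},N)=0\qquad(j\ge3).$$

Take $N=\Gamma(\Sigma_m,\mathcal F)$. Then $\mathcal F$ is the restriction of $\widetilde N$ to $\operatorname{Spec}D\setminus V(\mathfrak a)$, and $H^i(\Sigma_m,\mathcal F)=H^{i+1}_{\mathfrak a}(N)$ for $i\ge1$. ∎

*Proof of Theorem C.* For any $Q$, the stack $P$ is affine over $\operatorname{Fr}(V)$, so it is a quasi-affine scheme. By Lemma 3.1, it suffices to choose $Q$ so that there is an affine morphism $P\to\Sigma_m$.

Let $n$ be the rank of $V$, and put $U=\operatorname{Fr}(V)$ and $A=\Gamma(U,\mathcal O)$. Then $U$ is open in $\operatorname{Spec}A$. By flat base change, the action of $\mathrm{GL}_{n,\mathbb Z}$ on $U$ extends to $\operatorname{Spec}A$. Let $\mathfrak b\subset A$ be the radical ideal of the complement of $U$. This ideal is a $\mathrm{GL}_n$-submodule, because the complement is invariant and $(A/\mathfrak b)\otimes\mathbb Z[\mathrm{GL}_n]$ is reduced.

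Choose $f_1,\dots,f_s\in\mathfrak b$ whose nonvanishing loci cover $U$. By Lemma 2.3 over $\mathbb Z$, there is a finite free representation $L$ of $\mathrm{GL}_{n,\mathbb Z}$ and an equivariant map $L\to\mathfrak b$ whose image contains all the $f_i$. After adding trivial summands that map to zero, we may assume that $m=\operatorname{rank}L\ge2$. We obtain an equivariant morphism
$$\operatorname{Spec}A\to\operatorname{Spec}\operatorname{Sym}L=\mathbb A^m_{\mathbb Z}.$$
The preimage of the complement of the zero section is exactly $U$. So the restriction $\varphi:U\to\mathbb A^m\setminus0$ is affine.

Let $E$ be the vector bundle on $X=[U/\mathrm{GL}_n]$ associated with $L^\vee$. The equivariant map $\varphi$ defines a nowhere vanishing section of $E$. Let $Q$ be the quotient of $E$ by this section. It is a vector bundle of rank $m-1$. We have $Q|_U=\varphi^*Q_0$, where $Q_0=\mathcal O^m/\mathcal O x$ and $x$ is the tautological vector on $\mathbb A^m\setminus0$. Hence
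$$P=\operatorname{Fr}(Q|_U)=U\times_{\mathbb A^m\setminus0}\operatorname{Fr}(Q_0)$$
is affine over $\operatorname{Fr}(Q_0)$.

A point of $\operatorname{Fr}(Q_0)$ with values in a scheme is a surjection $\beta:\mathcal O^m\to\mathcal O^{m-1}$ together with a basis $x$ of the line bundle $\ker\beta$. Forgetting $x$ makes $\operatorname{Fr}(Q_0)$ a $\mathbb G_m$-torsor over $\Sigma_m$. So $P\to\operatorname{Fr}(Q_0)\to\Sigma_m$ is affine. ∎

## 4. Extending the differential of a representation

In this section $H=\mathrm{GL}_n\times\mathrm{GL}_{n'}$ over $\mathbb Z$, and $\Lambda=\mathbb Z^n$ is the standard representation of the first factor. Fix a prime $p$. A bar denotes reduction modulo $p$, and $\mathfrak h=\operatorname{Lie}\bar H$ carries the adjoint action.

Let $B\subset\bar H$ be the lower triangular Borel subgroup. For a dominant weight $\lambda$, let $\nabla(\lambda)=\operatorname{ind}_B^{\bar H}\lambda$, and let $\Delta(\lambda)$ be the Weyl module. Let $\rho$ be the weight with components $(n-1,\dots,1,0)$ and $(n'-1,\dots,1,0)$. It pairs to $1$ with every simple coroot. We use four standard facts.

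- **(R1)** $\Delta(\lambda)$ is the reduction of a finite free representation of $H$ over $\mathbb Z$ [Ja, II.8.3].
- **(R2)** For $\lambda=(p^r-1)\rho$, the module $\nabla(\lambda)$ is simple, so $\Delta(\lambda)\cong\nabla(\lambda)$. Indeed, its restriction to the derived group is the Steinberg module [Ja, II.3.18].
- **(R3)** Kempf vanishing: $R^i\operatorname{ind}_B^{\bar H}\mu=0$ for dominant $\mu$ and $i>0$ [Ja, II.4.5].
- **(R4)** $\operatorname{Ext}^1_{\bar H}(\Delta(\lambda),\nabla(\mu))=0$ for all dominant $\lambda,\mu$ [Ja, II.4.13].

**Proposition 4.1.** *Let $\mathfrak h\subset M$ be an inclusion of finite-dimensional $\bar H$-modules. There is a nonzero finite free representation $S$ of $H$ over $\mathbb Z$ with the following property. If $\sigma$ denotes the representation of $H$ on*
$$W=S\oplus(\Lambda\otimes S),$$
*then $d\sigma:\mathfrak h\to\operatorname{End}(\bar W)$ extends to an $\bar H$-linear map $M\to\operatorname{End}(\bar W)$.*

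*Proof.* Put
$$N=(M/\mathfrak h)^\vee\otimes\operatorname{End}(\mathbb F_p\oplus\bar\Lambda).$$
Take $\lambda=(p^r-1)\rho$, with $r\ge1$ so large that $\lambda+\mu$ is dominant for every weight $\mu$ of $N$. By (R1) and (R2), there is an $S$ with $\bar S\cong\Delta(\lambda)\cong\nabla(\lambda)$.

The $B$-module $N\otimes\lambda$ has a filtration whose quotients are the characters $\lambda+\mu$. By the tensor identity and (R3), the module $N\otimes\nabla(\lambda)=\operatorname{ind}_B^{\bar H}(N\otimes\lambda)$ has a filtration with quotients $\nabla(\lambda+\mu)$.

Since $\operatorname{End}(\bar W)=\operatorname{End}(\mathbb F_p\oplus\bar\Lambda)\otimes\bar S^\vee\otimes\bar S$, fact (R4) gives
$$\operatorname{Ext}^1_{\bar H}\bigl(M/\mathfrak h,\operatorname{End}(\bar W)\bigr)=\operatorname{Ext}^1_{\bar H}\bigl(\Delta(\lambda),N\otimes\nabla(\lambda)\bigr)=0 .$$
So every $\bar H$-linear map $\mathfrak h\to\operatorname{End}(\bar W)$ extends to $M$. In particular, $d\sigma$ does. ∎

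## 5. Proof of Theorem B

**Step 1: dévissage.** Let $I$ be the ideal of $X_0$. Suppose that $I^e=0$ and $p_1\cdots p_sI=0$, where the $p_i$ are primes, not necessarily distinct. The ideals
$$p_1\cdots p_iI^j+I^{j+1}\qquad(1\le j<e,\ 0\le i\le s)$$
form a finite chain from $I$ to $0$. Each successive quotient has square zero and is killed by a prime. By induction we may assume that
$$I^2=0,\qquad pI=0$$
for a prime $p$. Then $I$ is a quasi-coherent sheaf on $X_0$, and $X$ is quasi-compact with affine diagonal.

**Step 2: choice of a torsor.** Let $V$ be a tensor generator on $X_0$ of rank $n\ge1$. Choose $Q$, of rank $n'$, as in Theorem C. Then
$$\pi:P=\operatorname{Fr}(V)\times_{X_0}\operatorname{Fr}(Q)\to X_0$$
is a torsor under $H=\mathrm{GL}_n\times\mathrm{GL}_{n'}$, and
$$H^2(P,\pi^*I)=0.\tag{1}$$

We use the notation of Section 4. For any $H$-module $M$, let $M_P$ be the associated quasi-coherent sheaf on $X_0$. Thus $\Lambda_P=V$ and $\mathbb Z[H]_P=\pi_*\mathcal O_P$. For an $\bar H$-module $M$ of any dimension, put
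$$I(M)=M_P\otimes_{\mathcal O_{X_0}}I .$$
Wherever $P$ is trivialized, this sheaf is $M\otimes_{\mathbb F_p}I$. The functor $M\mapsto I(M)$ commutes with filtered colimits.

**Step 3: the obstruction class.** We recall the construction of a class $\omega\in H^2(X_0,I(\mathfrak h))$ with the following property.

> (∗) Let $\sigma:H\to\mathrm{GL}(W)$ be a finite free representation over $\mathbb Z$. If $d\sigma$ sends $\omega$ to zero in $H^2(X_0,I(\operatorname{End}\bar W))$, then $W_P$ extends to a vector bundle on $X$.

Choose a smooth surjection $T\to X$ with $T$ affine, and write $T_0^j=T^j\times_XX_0$. Torsors under $H$ on schemes are Zariski locally trivial. So, after replacing $T$ by a finite disjoint union of affine opens, we may trivialize $P$ on $T^0_0$. Then $P$ is given by an element $g\in H(T^1_0)$ with $g_{01}g_{12}=g_{02}$ on $T^2_0$.

Since $T^1$ is affine and $H$ is smooth, $g$ lifts to some $\tilde g\in H(T^1)$. Since $T^2\to X$ is flat, the ideal of $T_0^2$ in $T^2$ is the pullback of $I$. Hence
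$$\tilde g_{01}\,\tilde g_{12}\,\tilde g_{02}^{-1}=1+c,\qquad c\in\mathfrak h\otimes_{\mathbb F_p}\Gamma(T^2,I).$$
Trivialize $P$ on each $T^j_0$ using the first projection. Comparing the two bracketings of $\tilde g_{01}\tilde g_{12}\tilde g_{23}$ gives
$$c_{012}+c_{023}=\operatorname{Ad}(g_{01})c_{123}+c_{013}.$$
So $c$ is a Čech 2-cocycle with values in $I(\mathfrak h)$. Let $\omega$ be its class.

We have $\sigma(1+c)=1+d\sigma(c)$. Under the hypothesis of (∗), there is an element $b\in\operatorname{End}(\bar W)\otimes\Gamma(T^1,I)$ with
$$d\sigma(c)=b_{01}+\operatorname{Ad}(\sigma(g_{01}))b_{12}-b_{02}.$$
Because $I^2=0$, the element $(1-b)\sigma(\tilde g)\in\mathrm{GL}(W)(T^1)$ satisfies the cocycle condition. It reduces to $\sigma(g)$, so it defines a vector bundle on $X$ extending $W_P$. This proves (∗).

**Step 4: killing the obstruction.** Let $C=\mathfrak h\otimes\mathbb F_p[\bar H]$, with $\bar H$ acting only on the second factor, by the regular representation. The coaction is an injective $\bar H$-linear map $\mathfrak h\to C$.

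Since $\pi$ is affine and $pI=0$, we have
$$I(\mathbb F_p[\bar H])=\pi_*\mathcal O_P\otimes I=\pi_*\pi^*I .$$
So (1) gives $H^2(X_0,I(C))=0$.

The module $C$ is the filtered union of its finite-dimensional $\bar H$-submodules $M$ containing $\mathfrak h$. Cohomology commutes with filtered colimits. Hence $\omega$ maps to zero in $H^2(X_0,I(M))$ for one such $M$.

**Step 5: conclusion.** Apply Proposition 4.1 to this $M$, obtaining $S$, $W$ and $\sigma$. The map $d\sigma$ factors through $M$, so it kills $\omega$. By (∗), the bundle
$$W_P=S_P\oplus(V\otimes S_P)$$
extends to a vector bundle on $X$. By Lemma 2.1(b), $W_P$ is a tensor generator on $X_0$. By Lemma 2.2, its extension is a tensor generator on $X$. So $X$ is basic. ∎

## 6. Proof of Theorem A

**(1)⇒(2).** Let $\mathfrak n$ be the nilradical of $R$. It is finitely generated and nilpotent, and $\mathfrak n\otimes\mathbb Q=0$. So it is killed by a positive integer.

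Let $G$ be flat, affine and of finite type over $R$, and let $G_0$ be its restriction to $R_{\rm red}$. By Lemma 2.3, the Noetherian stack $BG_0$ has the resolution property. By the Totaro–Gross theorem it is basic. It is the closed substack of $BG$ defined by $\mathfrak n\mathcal O_{BG}$, so $BG$ is basic by Theorem B. By Lemma 2.4, $G$ is strongly linear.

**(2)⇒(3)** is immediate.

**(3)⇒(1).** Suppose that $R\otimes\mathbb Q$ is not reduced. Then it contains a nonzero element of square zero. Multiplying by a suitable positive integer, we find $\varepsilon\in R$ with $\varepsilon^2=0$ and with nonzero image in $R\otimes\mathbb Q$. The next proposition then contradicts (3). Its proof is the classical determinant argument for the Heisenberg commutation relation.

**Proposition 6.1.** *Let $R$ be any ring, and let $\varepsilon\in R$ have square zero and nonzero image in $R\otimes\mathbb Q$. Give $G=\mathbb A^2_R\times\mathbb G_{m,R}$ the multiplication*
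$$(x,y,z)(x',y',z')=\bigl(x+x',\ y+y',\ zz'(1+\varepsilon xy')\bigr).$$
*Then $G$ is a smooth affine group scheme with fibres $\mathbb G_a^2\times\mathbb G_m$, and it is not linear.*

*Proof.* The factor $1+\varepsilon xy'$ is bimultiplicative in $(x,y)$ and $(x',y')$. So the formula defines a central extension of $\mathbb G_a^2$ by $\mathbb G_m$. It is the direct product on every fibre, since $\varepsilon$ is nilpotent.

Linearity is preserved by base change. After localizing $R\otimes\mathbb Q$ at a suitable prime, we may assume that $R$ is a local $\mathbb Q$-algebra and $\varepsilon\ne0$.

Let $V$ be a finite free representation, and let $V=\bigoplus_jV_j$ be its weight decomposition under the central $\mathbb G_m$. Each $V_j$ is $G$-stable and free, of rank $d_j$ say. The points $a=(1,0,1)$ and $b=(0,1,1)$ satisfy
$$ab=(0,0,1+\varepsilon)\,ba .$$
Taking determinants on $V_j$ gives $(1+\varepsilon)^{jd_j}=1$, that is, $jd_j\varepsilon=0$. Hence $d_j=0$ for $j\neq0$. So $\mathbb G_m$ acts trivially on $V$, and $V$ is not faithful. ∎

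This completes the proof of Theorem A.

**Remark.** The hypothesis of Proposition 6.1 survives faithfully flat base change. So over $\mathbb C[\varepsilon]/(\varepsilon^2)$ this group is not linear even étale locally, contrary to [Si, Conjecture 10.4.2]. Its classifying stack also shows that the torsion hypothesis in Theorem B cannot be dropped.

## 7. Two further consequences

**Corollary 7.1.** *Let $X$ be a Noetherian algebraic stack with affine stabilizers such that $X\otimes\mathbb Q$ is reduced or empty. Then $X$ has the resolution property if and only if $X_{\rm red}$ does.*

*Proof.* The nilradical of $\mathcal O_X$ is coherent and vanishes after tensoring with $\mathbb Q$. So it is nilpotent and killed by a positive integer. By Theorem B, $X$ is basic if $X_{\rm red}$ is. Conversely, a closed substack of a basic stack is basic. Now apply the Totaro–Gross theorem. ∎

Theorem B also gives linearity over some singular reduced bases.

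**Corollary 7.2.** *Let $R$ be a Noetherian ring in which a prime $p$ is nilpotent. Let $R\to R'$ be a finite ring map inducing a universal homeomorphism on spectra. A flat affine $R$-group scheme $G$ of finite type is strongly linear if $G_{R'}$ is.*

*In particular, every flat affine group scheme of finite type over a geometrically unibranch affine curve over a field of characteristic $p$ is strongly linear.*

*Proof.* We may replace $R'$ by $R'/pR'$. Write $R'=R[x_1,\dots,x_s]$. Since the map on spectra is a universal homeomorphism, there are a power $q$ of $p$ and elements $a_i\in R$ mapping to $x_i^q$ [St, Tag 0CNF]. Put
$$R''=R[t_1,\dots,t_s]/(t_1^q-a_1,\dots,t_s^q-a_s).$$
This algebra is finite free over $R$, and $\operatorname{Spec}R''\to\operatorname{Spec}R$ is bijective. So the surjection $R''\to R'$ given by $t_i\mapsto x_i$ is bijective on spectra, and its kernel is nilpotent. By Lemma 2.4 and Theorem B, the stack $BG_{R''}$ is basic, so it has the resolution property.

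Let $M$ be a finitely generated $G$-module. Then $M\otimes_RR''$ is a quotient of a $G_{R''}$-module $L$ that is finite projective over $R''$. Viewed as a $G$-module, $L$ is finite projective over $R$. Moreover $M\otimes_RR''\cong M^{\oplus q^s}$ as $G$-modules, so $L$ surjects onto $M$. Thus $BG$ has the resolution property. By the Totaro–Gross theorem and Lemma 2.4, $G$ is strongly linear.

For the last assertion, take $R'$ to be the normalization of $R_{\rm red}$ and apply Theorem A to $R'$. ∎

Some hypothesis on the branches is needed. Over a nodal curve there are non-isotrivial tori [SGA3, X, 1.6], and these are not linear [Gi].
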